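\documentclass[reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathrsfs}
\usepackage{enumitem}
\usepackage[bookmarks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{coro}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[subsection]{Definition}
\newtheorem{exa}[subsection]{Example}

\theoremstyle{remark}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Shv}{\mathrm{Shv}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\length}{\operatorname{length}}
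\newcommand{\colim}{\operatornamewithlimits{colim}}

\begin{document}

\title{The $KH$-isomorphism conjecture for linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a subgroup of $GL_n(R)$, where $R$ is any commutative ring. We prove that $G$ satisfies the isomorphism conjecture of Bartels--L\"uck for homotopy algebraic $K$-theory, with coefficients in any additive category. The main step concerns a group acting linearly on a finite-dimensional vector space over a discretely valued field, with arbitrary residue field. We show that its assembly map relative to the stabilizers of lattices is an equivalence in every excisive, homotopy invariant and continuous homology theory. The proof is by transfer to the Berkovich flag variety. It follows that linear groups satisfy the $K$-theoretic Farrell--Jones conjecture after inverting $p$ over rings of characteristic $p$, and with finite coefficients over $\Q$-algebras. It also follows that the group ring of a torsion-free linear group over any skew field has no nontrivial idempotents.
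\end{abstract}

\maketitle

\section{Introduction}
In this text groups are discrete and rings are unital. We call a group \emph{linear} if it embeds into $GL_n(R)$ for some $n$ and some commutative ring $R$.

Corti\~nas--Thom \cite{cortho} introduced algebraic $kk$-theory in order to make the methods of Kasparov's $KK$-theory available in algebra, and they proved that it recovers Weibel's homotopy $K$-theory $KH$ \cite{weibel}. Two of its basic properties are excision and polynomial homotopy invariance. Garkusha \cite{garku} constructed the universal homology theory with these two properties, and Rodr\'iguez Cirone \cite{loop} gave an explicit model for it.

For operator algebras, a principal use of bivariant $K$-theory is to compute the $K$-theory of group algebras. The corresponding algebraic problem is the \emph{$KH$-isomorphism conjecture} of Bartels--L\"uck \cite{bl}, which Ellis--Rodr\'iguez Cirone have related to equivariant $kk$-theory \cite{erc}. Let $G$ be a group and let $\cA$ be a small additive category with an action of $G$. The conjecture, in its version with coefficients, predicts that the assembly map
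\begin{equation}\label{eq:intro}
H^G_*(E_{\Fin}G;KH_{\cA})\longrightarrow KH_*(\cA\rtimes G)
\end{equation}
is an isomorphism. Here $\Fin$ is the family of finite subgroups. For a ring $A$ and a torsion-free group $G$, it says that $KH_*(A[G])$ is the homology of $BG$ with coefficients in the spectrum $KH(A)$.

Bartels--L\"uck proved that a group acting on a tree inherits the conjecture from the stabilizers, and that the conjecture follows from the $K$-theoretic Farrell--Jones conjecture \cite{bl}. The latter is known for $GL_n(\Z)$ by Bartels--L\"uck--Reich--R\"uping \cite{blrr}, and for $GL_n(\Q)$ and $GL_n(\F_q(t))$ by R\"uping \cite{rueping}. The case of general linear groups is one of the standard open problems about it; see \cite{lueck}. In that generality, Ramras--Tessera--Yu \cite{rty} and Kasprowski \cite{kasprowski} obtained injectivity results under finiteness assumptions on the classifying space. To our knowledge, the surjectivity of \eqref{eq:intro} was open already for $SL_3(\Z[t])$ and $SL_3(\F_p[s,t])$. We prove the following.

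\begin{thm}[Theorem \ref{thm:main}]\label{thm:intro1}
Let $G$ be a linear group. Then \eqref{eq:intro} is an isomorphism for every small additive category $\cA$ with an action of $G$.
\end{thm}

We deduce this from a higher rank version of the theorem on trees. It holds for every homology theory that is excisive, homotopy invariant and continuous, in the sense of Definition \ref{defi:theory}.

\begin{thm}[Theorem \ref{thm:lattice}]\label{thm:intro2}
Let $K$ be a field with a discrete valuation and let $G\to GL_n(K)$ be a group homomorphism. Then the assembly map of $G$ relative to the subgroups that preserve a lattice in $K^n$ is an equivalence, for every such homology theory and all coefficients.
\end{thm}

The residue field of $K$ may be infinite, and this is what permits an induction on the transcendence degree. Over fields of positive characteristic, our proof of Theorem \ref{thm:intro1} uses no earlier case of the Farrell--Jones conjecture. In general it uses only the case of $GL_n(\Z)$.

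The proof of Theorem \ref{thm:intro2} has three steps. First, we tensor the coefficients with the category of sheaves on the Berkovich flag variety $Y$. The constant sheaf functor and its left adjoint play the roles of Kasparov's dual Dirac and Dirac elements, and their composite is the identity. Second, we cut $Y$ into finitely many invariant strata, on each of which the Iwasawa cocycle can be replaced by one with values in $\Z^n$. Homotopy invariance lets us pass to the associated $\Z^n$-covering. Third, we approximate this covering by \'etale spaces whose strata map equivariantly to the set of lattices. The last step works because a bounded set of unipotent triangular matrices generates a bounded group.

Several of these ingredients have antecedents. Transfers to compact contractible spaces go back to Farrell--Jones and were developed in \cite{blr}. As far as we know, their formulation by categories of sheaves is due to Bartels, Efimov and Nikolaus; it rests on Efimov's $K$-theory of dualizable categories \cite{efimov}, see also \cite{efimov2}. The relation between buildings and analytic flag varieties is due to Berkovich \cite{berkbook} and R\'emy--Thuillier--Werner \cite{rtw}. The second and third steps are modelled on the description of boundary crossed products as higher rank Cuntz--Krieger algebras \cite{rs}. The use of valuations to study linear groups follows Alperin--Shalen \cite{as} and Guentner--Higson--Weinberger \cite{ghw}. Groups acting on buildings were treated in operator $K$-theory by Kasparov--Skandalis \cite{ks}.

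Homotopy invariance is used only in Lemma \ref{lem:pv}, where it removes Nil-terms. We have no control over these terms, and so we do not prove the integral Farrell--Jones conjecture for linear groups. We do obtain it in the situations where Nil-terms are known to vanish (Corollary \ref{coro:fj}).

The sections are arranged as follows. Section \ref{sec:prelim} collects what we need about dualizable categories, sheaves and assembly maps. In Section \ref{sec:negligible} we give four criteria for the assembly map with coefficients in a $G$-space to be an equivalence, and in Section \ref{sec:transfer} we set up the transfer. In Section \ref{sec:heights} we construct the cocycles on the flag variety. Theorems \ref{thm:intro2} and \ref{thm:intro1} are proved in Sections \ref{sec:lattices} and \ref{sec:linear} respectively. Section \ref{sec:apps} contains the applications to algebraic $K$-theory and to Kaplansky's idempotent conjecture.

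\section{Preliminaries}\label{sec:prelim}
We use the language of $\infty$-categories \cite{htt,ha}.

\subsection{Dualizable categories}\label{subsec:dual}
Let $\fD$ be the $\infty$-category of dualizable, presentable, stable, $\Z$-linear $\infty$-categories. Its morphisms are the $\Z$-linear functors that have a colimit-preserving right adjoint. For example, the derived category $D(A)$ of modules over a dg ring or a small additive category belongs to $\fD$, and extension of scalars is a morphism in $\fD$. The symbol $\otimes$ denotes the tensor product over $D(\Z)$, and we put $\cC[s]:=\cC\otimes D(\Z[s])$.

The category $\fD$ is closed under $\otimes$. It has all colimits, and these are computed among presentable $\infty$-categories \cite[Section 1]{efimov}. Hence $\otimes$ distributes over colimits, and the colimit of a diagram is the limit of the diagram of right adjoints. Since $D(\Z)$ is generated by its unit, a colimit-preserving adjoint of a $\Z$-linear functor is again $\Z$-linear.

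A \emph{$G$-category} is a functor $\cC:BG\to\fD$; we write $\cC_{hG}$ for its colimit. An adjoint of an equivariant functor is canonically equivariant, and so are the unit and the counit. An \emph{extension} is a cofiber sequence $\cC'\to\cC\to\cC''$ in $\fD$ whose first functor is fully faithful. The last condition says that the unit of an adjunction is invertible. It follows that tensor products preserve extensions, and that $(?)_{hG}$ sends extensions of $G$-categories to extensions.

\begin{defi}\label{defi:theory}
A \emph{homology theory} is a functor $\bE$ from $\fD$ to a cocomplete stable $\infty$-category, with $\bE(0)=0$, that has the following properties:
\begin{enumerate}[label=(\roman*)]
\item (excision) $\bE$ sends extensions to cofiber sequences;
\item (homotopy invariance) $\bE(\cC)\to\bE(\cC[s])$ is an equivalence for all $\cC$;
\item (continuity) $\bE$ preserves filtered colimits.
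\end{enumerate}
Note that $\bE$ then preserves arbitrary direct sums.
\end{defi}

\begin{exa}\label{exa:kh}
Efimov extended nonconnective $K$-theory from compactly generated to dualizable categories, in such a way that excision and continuity hold \cite[Section 4]{efimov}. Let $\Z^{\Delta^\bullet}$ be the simplicial ring of polynomial functions on the simplices. Then
\[KH(\cC):=\colim_{[q]\in\Delta^{\mathrm{op}}}K\left(\cC\otimes D(\Z^{\Delta^q})\right)\]
is a homology theory. For a ring $A$, the spectrum $KH(D(A))$ is Weibel's $KH(A)$.
\end{exa}

\subsection{Sheaves}\label{subsec:sheaves}
Call a topological space \emph{admissible} if it is covered by open subspaces that are locally compact and Hausdorff. A locally closed subspace of an admissible space is admissible, and so is an \'etale space over it. We do not require admissible spaces to be Hausdorff. Let $\Shv(Y)$ be the $\infty$-category of sheaves on $Y$ with values in $D(\Z)$. We will use the following standard facts.
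\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} If $f$ is a local homeomorphism, then $f^*$ has a left adjoint $f_!$.
\item\label{S2} Let $Z_\bullet$ be a diagram of \'etale spaces over $Y$ whose colimit in the $\infty$-topos of $Y$ is the final object. Then $\Shv(Y)$ is the limit of the $\Shv(Z_\bullet)$ along the functors $f^*$, and thus their colimit along the functors $f_!$. This is descent \cite[Section 6.1.3]{htt}. It applies to the \v{C}ech nerve of an open cover, to the action on a principal covering, and to a sequence of sheaves of sets whose colimit is the final sheaf.
\item\label{S3} If $Y$ is admissible, then $\Shv(Y)\in\fD$. For locally compact Hausdorff spaces see \cite[Section 6]{efimov}; the general case follows from \ref{S2}. The functors $f_!$ are morphisms in $\fD$, because $f^*$ preserves colimits.
\item\label{S4} If $U$ is open in an admissible space $Y$, then $\Shv(U)\to\Shv(Y)\to\Shv(Y\setminus U)$ is an extension; see \cite[Section 7.3.2]{htt}.
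\end{enumerate}
An action of $G$ on an admissible space $Y$ makes $\Shv(Y)$ into a $G$-category, and the constructions above are compatible with such actions. We regard sets as discrete spaces. For a set $T$ we have $\Shv(Y\times T)\simeq\Shv(Y)\otimes\Shv(T)$.

\subsection{Assembly maps}\label{subsec:assembly}
Fix a homology theory $\bE$ and a $G$-category $\cC$. For a simplicial $G$-set $W$, put:
\[H^G(W;\cC):=\colim_{[q]\in\Delta^{\mathrm{op}}}\bE\left((\cC\otimes\Shv(W_q))_{hG}\right)\]
This functor preserves equivariant simplicial homotopies and sends disjoint unions to direct sums. For a subgroup $H\subseteq G$ we have $H^G(G/H\times W;\cC)\simeq H^H(W;\cC)$. In particular $H^G(G/H;\cC)\simeq\bE(\cC_{hH})$, and $H^G(?;\cC)$ is the equivariant homology theory of Davis--L\"uck \cite{dl} with these values on orbits.

For a $G$-set $T$, let $\cF(T)$ be the family of those subgroups that fix a point of $T$. The simplicial $G$-set $T^{\bullet+1}$ is a model for the classifying space $E_{\cF(T)}G$. Up to equivariant simplicial homotopy equivalence, it depends only on $\cF(T)$. We write
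\[N^G(T;\cC):=\operatorname{cofiber}\left(H^G(T^{\bullet+1};\cC)\longrightarrow\bE(\cC_{hG})\right)\]
for the cofiber of the \emph{assembly map} relative to $\cF(T)$. If $\cA$ is an additive category with an action of $G$, then $D(\cA)_{hH}\simeq D(\cA\rtimes H)$, naturally in $G/H$. Thus for $\bE=KH$, $\cC=D(\cA)$ and $\cF(T)=\Fin$ we recover \eqref{eq:intro}; compare \cite[Section 1]{bkw}.

\begin{lem}[cf. \cite{bl}]\label{lem:formal}
Let $T$ and $T'$ be $G$-sets.
\begin{enumerate}[label=(\roman*)]
\item\label{item:exact} The functor $N^G(T;?)$ sends extensions of $G$-categories to cofiber sequences, inverts $\cC\to\cC[s]$ and preserves filtered colimits.
\item\label{item:trans} Suppose that $\cF(T')\subseteq\cF(T)$, that $N^G(T;\cC)=0$, and that $N^H(T';\cC)=0$ for all $H\in\cF(T)$. Then $N^G(T';\cC)=0$.
\item\label{item:union} If $N^H(T;\cC)=0$ for all finitely generated subgroups $H\subseteq G$, then $N^G(T;\cC)=0$.
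\end{enumerate}
\end{lem}
\begin{proof}
Part \ref{item:exact} follows from Section \ref{subsec:dual} and Definition \ref{defi:theory}.

For \ref{item:trans}, note that each $T^{q+1}$ is a disjoint union of orbits $G/H$ with $H\in\cF(T)$. By hypothesis, the projection $T^{q+1}\times (T')^{\bullet+1}\to T^{q+1}$ is then inverted by $H^G(?;\cC)$. Hence so is the projection $(T\times T')^{\bullet+1}\to T^{\bullet+1}$. The projection onto $(T')^{\bullet+1}$ is inverted as well, since $\cF(T\times T')=\cF(T')$. It follows that $N^G(T';\cC)\simeq N^G(T;\cC)=0$.

For \ref{item:union}, note that $BG$ is the filtered colimit of the spaces $BH$. By continuity, $N^G(T;\cC)$ is the colimit of the objects $N^H(T;\cC)$.
\end{proof}

\section{Negligible spaces}\label{sec:negligible}
In this section and the next one we fix a homology theory $\bE$, a group $G$ and a $G$-set $T$. We begin with a form of the Pimsner--Voiculescu sequence.

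\begin{lem}[cf. \cite{cortho,tabuada}]\label{lem:pv}
Let $\cC$ be a $(G\times\Z^n)$-category such that $N^G(T;\cC)=0$. Then $N^G(T;\cC_{h\Z^n})=0$.
\end{lem}
\begin{proof}
By induction, it suffices to treat the case $n=1$. Let $B$ be a dg ring with an additional $\Z$-grading, called the weight. Write $\cG(B)$ for the derived category of weight graded dg $B$-modules, on which $\Z$ acts by shifting weights. Put:
\[\Psi(B):=N^G\left(T;(\cC\otimes\cG(B))_{h\Z}\right)\]
This is functorial in $B$. The category $\cG(\Z)$ is a direct sum of copies of $D(\Z)$ that are permuted freely and transitively by $\Z$. Hence $\Psi(\Z)\simeq N^G(T;\cC)=0$.

Suppose that the weights of $B$ are all nonnegative or all nonpositive, and that its part of weight zero is $\Z$. Let $s$ have weight zero, and let $B\to B[s]$ be the homomorphism that multiplies the part of weight $w$ by $s^{|w|}$. This is a homotopy between the identity of $B$ and a homomorphism that factors through $\Z$. Since $\Psi$ inverts $B\to B[s]$, we get $\Psi(B)=0$.

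Now let $x$ have weight $1$. The kernel of the localization $\cG(\Z[x])\to\cG(\Z[x^{\pm1}])$ is generated by the weight shifts of the Koszul complex of $x$, which is compact. The identity between the two terms of this complex is a closed endomorphism $\varepsilon$ of cohomological degree $1$ and weight $-1$. The resulting map from $\Z[\varepsilon]/(\varepsilon^2)$ to the endomorphism dg ring is a quasi-isomorphism. We thus have an extension of $\Z$-categories:
\[\cG(\Z[\varepsilon]/(\varepsilon^2))\longrightarrow\cG(\Z[x])\longrightarrow\cG(\Z[x^{\pm1}])\]
By the previous paragraph and Lemma \ref{lem:formal} \ref{item:exact}, $\Psi(\Z[x^{\pm1}])=0$. Finally, multiplication by $x$ makes the generator $\Z[x^{\pm1}]$ of $\cG(\Z[x^{\pm1}])$ into an equivariant object. This identifies $\cG(\Z[x^{\pm1}])$ with $D(\Z)$ endowed with the trivial action, so that $\Psi(\Z[x^{\pm1}])\simeq N^G(T;\cC_{h\Z})$.
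\end{proof}

\begin{defi}
An admissible $G$-space $Y$ is \emph{negligible} if $N^G(T;\cC\otimes\Shv(Y))=0$ for every $G$-category $\cC$.
\end{defi}

\begin{prop}\label{prop:negligible}
An admissible $G$-space $Y$ is negligible in each of the following cases.
\begin{enumerate}[label=(\roman*)]
\item\label{item:map} There is a locally constant equivariant map $Y\to T$.
\item\label{item:strata} There is a bounded, invariant, lower semicontinuous function $\rho:Y\to\Z$ whose level sets are negligible.
\item\label{item:etale} There is a sequence $Z_1\to Z_2\to\cdots$ of negligible \'etale $G$-spaces over $Y$ such that, over each point of $Y$, the colimit of the fibers has exactly one element.
\item\label{item:cover} There is a $G$-equivariant principal $\Z^n$-covering $\widetilde{Y}\to Y$ with $\widetilde{Y}$ negligible. Here the actions of $G$ and $\Z^n$ on $\widetilde{Y}$ are required to commute.
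\end{enumerate}
\end{prop}
\begin{proof}
The assembly map with coefficients in $\cC\otimes\Shv(Y)$ is obtained by applying the functor $\bE((\cC\otimes\Shv(?))_{hG})$ to the augmented simplicial $G$-space $Y\times T^{\bullet+1}\to Y$. In case \ref{item:map}, the given map provides extra degeneracies, which are equivariant local homeomorphisms. So the assembly map is an equivalence.

In case \ref{item:strata}, the subsets $\{\rho\geq r\}$ form a finite filtration of $Y$ by invariant open subsets. We conclude by \ref{S4} and Lemma \ref{lem:formal} \ref{item:exact}.

In case \ref{item:etale}, we have $\Shv(Y)\simeq\colim_m\Shv(Z_m)$ by \ref{S2}, and Lemma \ref{lem:formal} \ref{item:exact} applies again.

In case \ref{item:cover}, we have $\cC\otimes\Shv(Y)\simeq(\cC\otimes\Shv(\widetilde{Y}))_{h\Z^n}$ by \ref{S2}, and we conclude by Lemma \ref{lem:pv}.
\end{proof}

\section{The transfer}\label{sec:transfer}

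\begin{lem}\label{lem:transfer}
Let $Y$ be a compact Hausdorff $G$-space of finite covering dimension. Suppose that $Y$ is contractible and has a basis of contractible open subsets. If $Y$ is negligible, then $N^G(T;\cC)=0$ for every $G$-category $\cC$.
\end{lem}
\begin{proof}
Let $p$ be the map from $Y$ to a point. As $Y$ is compact and Hausdorff, $p_*$ preserves colimits \cite[Section 7.3.4]{htt}. So $p^*:D(\Z)\to\Shv(Y)$ is a morphism in $\fD$.

Sheaf cohomology with constant coefficients is homotopy invariant \cite[Section A.2]{ha}. Hence $M\to\Gamma(U,p^*M)$ is an equivalence for every $M\in D(\Z)$ and every contractible open subset $U$. Taking $U=Y$, we see that $p^*$ is fully faithful. Moreover, for any diagram $(M_a)$ in $D(\Z)$, the map
\[p^*\lim M_a\longrightarrow\lim p^*M_a\]
is an equivalence on sections over each contractible $U$, and therefore on stalks. Since $Y$ has finite dimension, stalks detect equivalences \cite[Section 7.2]{htt}. Thus $p^*$ preserves limits and has a left adjoint $p_\sharp$.

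The functor $p_\sharp$ is a morphism in $\fD$, because its right adjoint $p^*$ preserves colimits. It is equivariant, because $p^*$ is. The counit $p_\sharp p^*\to\mathrm{id}$ is an equivariant equivalence, because $p^*$ is fully faithful. It follows that the $G$-category $\cC$ is a retract of $\cC\otimes\Shv(Y)$. Then $N^G(T;\cC)$ is a retract of $N^G(T;\cC\otimes\Shv(Y))=0$.
\end{proof}

We will apply Lemma \ref{lem:transfer} to the space in the following theorem.

\begin{thm}[Berkovich]\label{thm:berk}
Let $K$ be a field that is complete with respect to a discrete valuation. Let $Y$ be the Berkovich analytification of the variety of complete flags in $K^n$. Then $Y$ is a compact Hausdorff space of finite covering dimension. It is contractible and has a basis of contractible open subsets.
\end{thm}
\begin{proof}
The analytification of a projective variety is compact and Hausdorff, and its covering dimension is at most the dimension of the variety \cite[Theorems 3.4.8 and 3.2.6]{berkbook}. A smooth analytic space over a nontrivially valued field has a basis of contractible open subsets \cite[Theorem 9.1]{berk}. The flag variety has a smooth projective model over the valuation ring, with connected special fiber. The skeleton of such a model is a single point, and it is a deformation retract of $Y$ \cite[Theorem 5.2]{berk}.
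\end{proof}

\section{Heights on the flag variety}\label{sec:heights}
Let $K$ be complete with respect to a discrete valuation $v:K^\times\twoheadrightarrow\Z$, with valuation ring $\cO$ and uniformizer $\pi$. Let $\cL$ be the set of $\cO$-lattices in $K^n$, and let $Y$ be as in Theorem \ref{thm:berk}. The group $GL_n(K)$ acts on both.

A point $y\in Y$ has a completed residue field $K_y$. This field carries a real valued valuation that extends $v$ and that we still denote by $v$. Let $\cO_y$ be its valuation ring. The point $y$ determines a complete flag $V_1\subset\dots\subset V_n=K_y^n$. For $L\in\cL$, put $L_y:=L\otimes_{\cO}\cO_y\subset K_y^n$. For $0\neq\omega\in\Lambda^iK_y^n$, let $h(L,\omega)\in\R$ be the least valuation of a coordinate of $\omega$ in an $\cO_y$-basis of $\Lambda^iL_y$. This does not depend on the basis. Choose a generator $\omega_i$ of the line $\Lambda^iV_i$ and define:
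\[\beta_i(L,L',y):=h(L,\omega_i)-h(L',\omega_i)\qquad(1\leq i\leq n)\]
This does not depend on $\omega_i$, and it has the following properties.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} We have $\beta_i(L,L',y)+\beta_i(L',L'',y)=\beta_i(L,L'',y)$.
\item\label{B2} We have $\beta_i(gL,gL',gy)=\beta_i(L,L',y)$ for all $g\in GL_n(K)$.
\item\label{B3} We have $\beta_i(\pi^{-1}L,L,y)=i$. If $L'\subseteq L$, then $\beta_n(L,L',y)=\length(L/L')$.
\item\label{B4} The function $\beta_i(L,L',?)$ is continuous on $Y$.
\end{enumerate}
To see \ref{B4}, trivialize the line bundle $\Lambda^iV_i$ on a Zariski open subset. The coordinates of $\omega_i$ in a basis of $\Lambda^iL$ are then regular functions without common zeros, so the minimum of their valuations is a continuous real function.

Our next goal is to replace the $\beta_i$ by locally constant functions with integer values. Fix a lattice $L_0$ and put:
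\[\Gamma_i(y):=\{\beta_i(L,L_0,y):L\in\cL\}\subset\R,\qquad\nu_i(y):=\#\left(\Gamma_i(y)/i\Z\right)\]
The definition of $\nu_i$ makes sense because $\Gamma_i(y)$ is stable under translation by $i\Z$, by \ref{B3}. A different choice of $L_0$ translates $\Gamma_i(y)$. Thus $\nu_i$ is independent of $L_0$ and invariant under $GL_n(K)$.

\begin{lem}\label{lem:finite}
We have $\nu_i(y)\leq i\binom{n}{i}$ for all $y\in Y$.
\end{lem}
\begin{proof}
Each number $h(L,\omega_i)$ is the valuation of a nonzero element of the $K$-subspace of $K_y$ spanned by the standard coordinates of $\omega_i$. This subspace has dimension at most $\binom{n}{i}$. Nonzero elements of $K_y$ whose valuations are pairwise distinct modulo $\Z$ are linearly independent over $K$. So $\Gamma_i(y)$ meets at most $\binom{n}{i}$ cosets of $\Z$.
\end{proof}

By Lemma \ref{lem:finite}, there is an increasing bijection $\theta:\Gamma_i(y)\to\Z$. It is unique up to a translation. Define:
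\[c_i(L,L',y):=\theta(\beta_i(L,L_0,y))-\theta(\beta_i(L',L_0,y)),\qquad c:=(c_1,\dots,c_n)\]
These integers do not depend on $\theta$ or on $L_0$, and they satisfy the analogues of \ref{B1} and \ref{B2}. Consecutive elements of $\Gamma_i(y)$ differ by at most $i$, and $\Gamma_n(y)=\Z$. Hence:
\begin{equation}\label{eq:compare}
|\beta_i(L,L',y)|\leq n\,|c_i(L,L',y)|,\qquad c_n=\beta_n
\end{equation}

\begin{lem}\label{lem:locconst}
The function $\nu:=\nu_1+\dots+\nu_n$ is lower semicontinuous on $Y$. For all $L,L'\in\cL$, the function $c(L,L',?)$ is locally constant on each level set of $\nu$.
\end{lem}
\begin{proof}
Fix $y_0\in Y$ and an index $i$. Put $q:=\nu_i(y_0)$ and $f_L:=\beta_i(L,L_0,?)$. Choose lattices $M_j$, for $j\in\Z$, such that $M_{j+q}=\pi^{-1}M_j$ and such that the numbers $f_{M_j}(y_0)$ list $\Gamma_i(y_0)$ in increasing order. Since $f_{M_{j+q}}=f_{M_j}+i$, the inequalities $f_{M_j}<f_{M_{j+1}}$ amount to finitely many conditions. By \ref{B4}, they all hold in a neighborhood of $y_0$. So $\nu_i\geq q$ in that neighborhood. This shows that each $\nu_i$, and hence $\nu$, is lower semicontinuous.

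Let $Y'$ be the level set of $\nu$ through $y_0$. As the sum of the $\nu_i$ is constant on $Y'$, each $\nu_i$ is constant on $Y'$ near $y_0$. Therefore, for $y\in Y'$ near $y_0$, the numbers $f_{M_j}(y)$ list all of $\Gamma_i(y)$ in increasing order.

Given $L\in\cL$, let $j$ be such that $f_L(y_0)=f_{M_j}(y_0)$. Then $f_{M_{j-1}}<f_L<f_{M_{j+1}}$ near $y_0$, which forces $f_L=f_{M_j}$ on $Y'$ near $y_0$. If $j'$ corresponds to $L'$ in the same way, then $c_i(L,L',y)=j-j'$ for all $y\in Y'$ near $y_0$.
\end{proof}

The next lemma says that a chain of lattices with bounded steps and bounded heights stays in a bounded region, however long the chain is.

\begin{lem}\label{lem:bounded}
Let $y\in Y$ and $m\geq1$. Let $M_0,\dots,M_q$ be lattices such that $M_{j+1}\subseteq\pi^{-m}M_j$ for all $j<q$, and $|\beta_i(M_j,M_0,y)|\leq2nm$ for all $i$ and $j$. Then $M_q\subseteq\pi^{-9n^2m}M_0$.
\end{lem}
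\begin{proof}
Every invertible matrix over the valued field $K_y$ is the product of an upper triangular matrix and an element of $GL_n(\cO_y)$. So each $(M_j)_y$ has an $\cO_y$-basis whose first $i$ vectors span $V_i$, for every $i$. Use such a basis of $(M_0)_y$ as coordinates. Then $(M_j)_y=g_j\cO_y^n$ with $g_j$ upper triangular and $g_0=1$. Write $g_j=u_jt_j$ with $u_j$ unipotent and $t_j$ diagonal.

The product of the first $i$ diagonal entries of $t_j$ has valuation $-\beta_i(M_j,M_0,y)$. Hence the diagonal entries of $t_j$ have valuations between $-4nm$ and $4nm$. The entries of $g_j^{-1}g_{j+1}$ have valuation at least $-m$. It follows that the entries of
\[u_j^{-1}u_{j+1}=t_j\,(g_j^{-1}g_{j+1})\,t_{j+1}^{-1}\]
have valuation at least $-e$, where $e:=9nm$.

The unipotent upper triangular matrices $u$ with $v(u_{ab})\geq-e(b-a)$ for all $a<b$ form a group. This group contains every $u_j^{-1}u_{j+1}$, and so it contains $u_q$. The entries of $g_q$ therefore have valuation at least $-e(n-1)-4nm\geq-9n^2m$. Thus $(M_q)_y\subseteq\pi^{-9n^2m}(M_0)_y$, and the result follows upon intersecting with $K^n$.
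\end{proof}

\section{Stabilizers of lattices}\label{sec:lattices}

\begin{thm}\label{thm:lattice}
Let $K$ be a field with a discrete valuation, let $G\to GL_n(K)$ be a group homomorphism, and let $\cL$ be the $G$-set of lattices in $K^n$. Then $N^G(\cL;\cC)=0$ for every homology theory $\bE$ and every $G$-category $\cC$.
\end{thm}
\begin{proof}
Completion induces an equivariant bijection on lattices, so we may assume that $K$ is complete. We use the notation of Section \ref{sec:heights}, and we take $T=\cL$ in the definition of negligible spaces. By Lemma \ref{lem:transfer} and Theorem \ref{thm:berk}, it suffices to show that $Y$ is negligible. By Lemmas \ref{lem:finite} and \ref{lem:locconst} and Proposition \ref{prop:negligible} \ref{item:strata}, it suffices to show this for each level set $Y'$ of $\nu$.

\emph{Step 1: the covering.} Let $\widetilde{Y}$ be the set of pairs $(y,b)$, where $y\in Y'$ and $b=(b_1,\dots,b_n):\cL\to\Z^n$ is a function such that:
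\[b(L)-b(L')=c(L,L',y)\qquad\text{for all }L,L'\in\cL\]
For each lattice $L$, the map $(y,b)\mapsto(y,b(L))$ is a bijection from $\widetilde{Y}$ to $Y'\times\Z^n$. By Lemma \ref{lem:locconst}, the topology that it induces on $\widetilde{Y}$ does not depend on $L$. In particular, $b(L)$ is a locally constant function of $(y,b)$ for every $L$.

The group $G$ acts on $\widetilde{Y}$ by $g(y,b):=(gy,b\circ g^{-1})$, and $\Z^n$ acts by adding constants to $b$. These actions commute, and $\widetilde{Y}\to Y'$ is a principal $\Z^n$-covering. By Proposition \ref{prop:negligible} \ref{item:cover}, it suffices to show that $\widetilde{Y}$ is negligible.

\emph{Step 2: the \'etale spaces.} For $m\geq1$, put:
\[P_m:=\left\{(L,y,b)\in\cL\times\widetilde{Y}:|b_i(L)|\leq m\text{ for all }i\right\}\]
This is an invariant open subset of $\cL\times\widetilde{Y}$, and so it is an \'etale $G$-space over $\widetilde{Y}$. Write $(L,y,b)\sim_m(L',y,b)$ if there are lattices $L=M_0,M_1,\dots,M_q=L'$ such that, for all $j$:
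\begin{equation}\label{eq:chain}
(M_j,y,b)\in P_m,\qquad\pi^mM_j\subseteq M_{j+1}\subseteq\pi^{-m}M_j
\end{equation}
This is an invariant equivalence relation on the fibers of $P_m$. It is open in $P_m\times_{\widetilde{Y}}P_m$, because a given chain that satisfies \eqref{eq:chain} at $(y,b)$ also satisfies it at all nearby points. Hence the quotient $Z_m:=P_m/\!\sim_m$ is an \'etale $G$-space over $\widetilde{Y}$. Write $[L,y,b]$ for the class of $(L,y,b)$.

The inclusions $P_m\subseteq P_{m+1}$ induce equivariant maps $Z_m\to Z_{m+1}$ over $\widetilde{Y}$. Given $(y,b)$ and two lattices $L$ and $L'$, the chain $L,L'$ satisfies \eqref{eq:chain} for all large $m$. So the colimit of the fibers of the $Z_m$ over $(y,b)$ has exactly one element. By Proposition \ref{prop:negligible} \ref{item:etale}, it suffices to show that each $Z_m$ is negligible.

\emph{Step 3: the map to $\cL$.} Fix $m$ and put $d:=9n^2m$. For $z=[L,y,b]\in Z_m$, define:
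\[M(z):=\sum_{(L',y,b)\sim_m(L,y,b)}L'\ \subseteq\ K^n\]
By \eqref{eq:compare}, a chain as in \eqref{eq:chain} satisfies $|\beta_i(M_j,M_0,y)|\leq2nm$. Lemma \ref{lem:bounded} then gives $L\subseteq M(z)\subseteq\pi^{-d}L$. Thus $M(z)$ is a lattice, and $M:Z_m\to\cL$ is an equivariant function.

Put $\rho(z):=b_n(M(z))$. This function is $G$-invariant. By \eqref{eq:compare} and \ref{B3}, we have $\rho(z)=b_n(L)+\length(M(z)/L)$. It follows that $-m\leq\rho\leq m+nd$.

Since $M(z)$ is a finitely generated $\cO$-module, it is the sum of finitely many of the lattices $L'$. The finitely many chains that join them to $L$ satisfy \eqref{eq:chain} at all points $(y',b')$ near $(y,b)$. Hence, for all $z'=[L,y',b']$ in a neighborhood of $z$, we have $M(z)\subseteq M(z')$. After shrinking this neighborhood, we also have $b'_n(M(z))=b_n(M(z))$, and therefore:
\[\rho(z')=\rho(z)+\length\left(M(z')/M(z)\right)\]
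This shows that $\rho$ is lower semicontinuous, and that $M$ is locally constant on each level set of $\rho$. These level sets are negligible by Proposition \ref{prop:negligible} \ref{item:map}. Then $Z_m$ is negligible by Proposition \ref{prop:negligible} \ref{item:strata}.
\end{proof}

\section{Linear groups}\label{sec:linear}
Fix a homology theory $\bE$, a group $G$ and a $G$-category $\cC$. Call a subgroup $H\subseteq G$ \emph{good} if its assembly map relative to the finite subgroups, with coefficients in $\cC$, is an equivalence. Finite subgroups are good. By Lemma \ref{lem:formal} \ref{item:union}, a subgroup is good if all its finitely generated subgroups are.

\begin{coro}\label{coro:step}
Let $K$ be a field with a discrete valuation, let $H\subseteq G$ be a subgroup and let $H\to GL_n(K)$ be a homomorphism. If all the subgroups of $H$ that preserve a lattice in $K^n$ are good, then $H$ is good.
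\end{coro}
\begin{proof}
A finite subgroup preserves a lattice, namely the sum of the translates of any lattice. So the result follows from Theorem \ref{thm:lattice} and Lemma \ref{lem:formal} \ref{item:trans}.
\end{proof}

The following is the only case of the Farrell--Jones conjecture that we need. It is the main theorem of \cite{blrr}, pulled back along a homomorphism by means of \cite[Corollary 4.3]{br}.

\begin{thm}[Bartels--L\"uck--Reich--R\"uping]\label{thm:blrr}
Let $\phi:H\to GL_n(\Z)$ be a group homomorphism and let $\cA$ be a small additive category with an action of $H$. Then the assembly map for nonconnective $K$-theory with coefficients in $\cA$, relative to the subgroups of $H$ whose image under $\phi$ is virtually cyclic, is an equivalence.
\end{thm}

\begin{prop}\label{prop:field}
Let $F$ be a field and let $\phi:G\to GL_n(F)$ be a homomorphism. Assume that one of the following conditions holds:
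\begin{enumerate}[label=(\alph*)]
\item\label{case:p} $F$ has positive characteristic;
\item\label{case:zero} $\bE=KH$ and $\cC=D(\cA)$, for a small additive category $\cA$ with an action of $G$.
\end{enumerate}
If all the subgroups of $G$ with finite image under $\phi$ are good, then $G$ is good.
\end{prop}
\begin{proof}
The hypotheses pass to subgroups, so at each stage of the proof we may assume that $G$ is finitely generated. Then we may take $F$ finitely generated over its prime field $k_0$, hence finite over some $k_0(t_1,\dots,t_r)$. After restricting scalars and increasing $n$, we may assume that $F=k_0(t_1,\dots,t_r)$. We argue by induction on $r$, for all $G$ and $n$ at once.

Let us first do the inductive step. Write $F=k(t)$ with $k=k_0(t_1,\dots,t_{r-1})$. We have $\phi(G)\subseteq GL_n(k[t,1/f])$ for some nonzero $f\in k[t]$. Let $S$ be the finite set of places of $F$ over $k$ that consists of $\infty$ and the prime factors of $f$. Apply Corollary \ref{coro:step} once for each place in $S$. This reduces us to showing that a subgroup $H$ is good if it preserves an $\cO_w$-lattice $L_w\subset F^n$ for every $w\in S$.

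For $w\notin S$, the group $H$ preserves $L_w:=\cO_w^n$. Put $W:=\bigcap_wL_w$, where $w$ runs over all places. The coordinates of the elements of $W$ have poles only in $S$, and these have bounded order. So $W$ is a finite-dimensional $k$-vector space, on which $H$ acts.

Choose $a$ such that the vectors $f^ae_1,\dots,f^ae_n$ lie in $L_w$ for all $w\neq\infty$. Upon replacing $L_\infty$ by $t^NL_\infty$ with $N$ large, we may assume that they lie in $W$. Then $W$ spans $F^n$ over $F$, and the homomorphism $H\to GL_k(W)$ has the same kernel as $\phi|_H$. Hence $H$ is good by the inductive hypothesis.

It remains to treat the case $r=0$. If $k_0$ is finite, then $\phi(G)$ is finite and $G$ is good by assumption. This completes the proof in case \ref{case:p}.

Now suppose that $F=\Q$, so that \ref{case:zero} holds. We have $\phi(G)\subseteq GL_n(\Z[1/f])$ for some integer $f\geq1$. Apply Corollary \ref{coro:step} at the primes dividing $f$. As above, it suffices to consider a subgroup $H$ that preserves a group $W$ with $f^a\Z^n\subseteq W\subseteq f^{-a}\Z^n$ for some $a$. After a change of basis, $\phi(H)\subseteq GL_n(\Z)$.

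Apply Theorem \ref{thm:blrr} to the additive categories $\cA\otimes\Z^{\Delta^q}$ and take the colimit over $[q]\in\Delta^{\mathrm{op}}$. We find that the conclusion of that theorem holds for $KH$ as well. By Lemma \ref{lem:formal} \ref{item:trans}, we may then assume that $\phi(H)$ is virtually cyclic. Such a group has a subgroup of finite index that embeds into $\F_2(t)^\times$, and the induced representation embeds $\phi(H)$ into some $GL_N(\F_2(t))$. So $H$ is good by case \ref{case:p}.
\end{proof}

\begin{thm}\label{thm:main}
Let $R$ be a commutative ring, let $G$ be a subgroup of $GL_n(R)$, and let $\cA$ be a small additive category with an action of $G$. Then the assembly map
\[H^G_*(E_{\Fin}G;KH_{\cA})\longrightarrow KH_*(\cA\rtimes G)\]
is an isomorphism.
\end{thm}
\begin{proof}
Take $\bE=KH$ and $\cC=D(\cA)$; we must show that $G$ is good. If $R$ is a field, this is Proposition \ref{prop:field} for an injective $\phi$.

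In general, we may assume that $G$ and $R$ are finitely generated. Then $R$ has finitely many minimal primes $\mathfrak{p}_1,\dots,\mathfrak{p}_r$, and their intersection $\mathfrak{n}$ is a nilpotent ideal. Apply Proposition \ref{prop:field} once for the fraction field of each $R/\mathfrak{p}_j$. This reduces us to subgroups $H$ that have finite image in every $GL_n(R/\mathfrak{p}_j)$, and hence in $GL_n(R/\mathfrak{n})$. Such an $H$ is virtually nilpotent, because $1+M_n(\mathfrak{n})$ is a nilpotent group. Its finitely generated subgroups are virtually polycyclic, so each of them embeds into some $GL_N(\Z)$ \cite[Chapter 5]{segal}. They are good by the case of a field, and thus $H$ is good.
\end{proof}

\begin{rem}
Case \ref{case:p} of Proposition \ref{prop:field} puts no restriction on $\bE$ or on $\cC$. For linear groups over a field of positive characteristic, the assembly map is therefore an equivalence in every homology theory, and in particular in the universal one.
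\end{rem}

\section{Applications}\label{sec:apps}
We now return to ordinary algebraic $K$-theory. The passage from $KH$ to $K$ below follows \cite{bl}.

\begin{coro}\label{coro:fj}
Let $G$ be a linear group, let $A$ be a ring and let $N\geq1$. Consider the assembly map for nonconnective $K$-theory:
\begin{equation}\label{eq:K}
H^G_*(E_{\Fin}G;K_A)\longrightarrow K_*(A[G])
\end{equation}
\begin{enumerate}[label=(\roman*)]
\item If $NA=0$, then \eqref{eq:K} becomes an isomorphism upon inverting $N$.
\item If $N$ is invertible in $A$, then the version of \eqref{eq:K} with coefficients in $\Z/N$ is an isomorphism.
\item Suppose that $A$ is regular noetherian and that the orders of the finite subgroups of $G$ are invertible in $A$. Then \eqref{eq:K} is split injective.
\end{enumerate}
\end{coro}
\begin{proof}
Let $B$ be a ring. The map $K(B)\to KH(B)$ is an equivalence after inverting $N$ if $NB=0$. It is an equivalence with coefficients in $\Z/N$ if $N$ is invertible in $B$; see \cite[Proposition 1.6]{weibel} for both facts. Apply them to $B=A[H]$ for all subgroups $H\subseteq G$. Then (i) and (ii) follow from Theorem \ref{thm:main}.

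In (iii), the ring $A[H]$ is regular noetherian for every finite subgroup $H$, so that $K(A[H])\simeq KH(A[H])$. By Theorem \ref{thm:main}, the composite of \eqref{eq:K} with $K_*(A[G])\to KH_*(A[G])$ is an isomorphism.
\end{proof}

Part (iii) requires no finiteness assumption on $G$ or on its classifying space. For example, $H_*(BG;K(\Z))\to K_*(\Z[G])$ is split injective for every torsion-free linear group $G$.

Our last application is Kaplansky's idempotent conjecture for linear groups, over skew fields of any characteristic. The argument adapts the one that Bartels--L\"uck--Reich used to deduce this conjecture from the Farrell--Jones conjecture \cite{blrapp}.

\begin{coro}\label{coro:idem}
Let $G$ be a torsion-free linear group and let $A$ be a skew field. Then $0$ and $1$ are the only idempotents of $A[G]$.
\end{coro}
\begin{proof}
Let $e\in A[G]$ be an idempotent. We may assume that $G$ is generated by the support of $e$. Then $G$ is residually finite by Malcev's theorem, since finitely generated commutative rings are residually finite.

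The spectrum $KH(A)\simeq K(A)$ is connective and has $\pi_0=\Z$. By Theorem \ref{thm:main}, the group $KH_0(A[G])$ is thus generated by the class of $1$. Write $[e]=r[1]$ with $r\in\Z$.

Let $Q$ be a finite quotient of $G$ and let $e_Q\in A[Q]$ be the image of $e$. The ring $A[Q]$ is artinian. Both $K_0$ and $KH_0$ are unchanged upon dividing out its radical, and they agree on semisimple rings. Hence $[e_Q]=r[1]$ in $K_0(A[Q])$, and:
\[\dim_A\left(A[Q]e_Q\right)=r\,|Q|\]
It follows that $r\in\{0,1\}$ and that $e_Q=r$. Now choose $Q$ so that $G\to Q$ is injective on the union of $\{1\}$ and the support of $e$. Then $e=r$.
\end{proof}

\end{document}
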